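# The critical temperature of the two-dimensional Kac–Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ferromagnetic Ising model on $\mathbb Z^2$ with a Kac interaction of range $\gamma^{-1}$ has critical inverse temperature $\beta_c=1+(\pi D)^{-1}\gamma^2\log\gamma^{-1}+O(\gamma^2)$, where $D$ is the rescaled variance of the interaction. The logarithmic term is the mass counterterm of the Euclidean $\phi^4_2$ theory. A lower bound of this order has been known since 1995, whereas the known upper bounds were of the form $1+\gamma^\alpha$ with a small exponent $\alpha$. We also prove that the spontaneous magnetisation obeys Landau's law in the whole range $\gamma^2\ll\beta-\beta_c\ll1$ predicted by the Ginzburg criterion. The interaction need not be reflection positive or of positive type. The proof uses a Hubbard–Stratonovich representation in a box with free boundary conditions, where the counterterm is a function of position.

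## 1. Introduction

An Ising model with a Kac interaction gives a configuration of spins $\sigma_x=\pm1$, $x\in\mathbb Z^2$, the formal weight
$$
\exp\Big(\frac\beta2\sum_{x,y}J(x-y)\sigma_x\sigma_y\Big),\qquad J(x)\approx\gamma^2j(\gamma x). \tag{1.1}
$$
Here $\beta$ is the inverse temperature, $j$ is a probability density, and $\gamma^{-1}$ is the range. Such interactions were introduced in [KUH63, LP66] as a bridge between short-range models and mean-field theory. As $\gamma\to0$, the free energy tends to that of the Curie–Weiss model, whose critical point is $\beta=1$.

For $\gamma>0$, mean-field theory must fail near the transition. The Ginzburg criterion predicts that it does so in a window of width $\gamma^2$, where the rescaled magnetisation behaves like the Euclidean $\phi^4_2$ field. That field requires an infinite mass counterterm, which the spin system can supply only through its temperature. The window should therefore be displaced from $\beta=1$ by a multiple of $\gamma^2\log\gamma^{-1}$, which exceeds its width. Simulations and formal expansions support this picture [LBB96, PRV99].

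In this paper we prove it. We show that
$$
\beta_c=1+\frac{\gamma^2}{\pi D}\log\frac1\gamma+O(\gamma^2),\qquad D=\gamma^2\sum_xJ(x)\,x_1^2, \tag{1.2}
$$
and that the spontaneous magnetisation is asymptotic to $\sqrt{3(\beta-\beta_c)}$ whenever $\gamma^2\ll\beta-\beta_c\ll1$.

Cassandro, Marra and Presutti [CMP95] proved that $\beta_c>1+b\gamma^2\log\gamma^{-1}$ for small $\gamma$ and every $b$ below an explicit constant. In the other direction, the convergence $\beta_c\to1$ was proved by Cassandro and Presutti [CP96] and by Bovier and Zahradník [BZ97]. The latter obtained $\beta_c\le1+\gamma^\alpha$ for a small explicit $\alpha>0$. To our knowledge, no upper bound of the predicted order was available.

The difficulty is one of precision. At distance $\lambda$ from the critical point, ordering lowers the free energy by about $\lambda^2$ per site, which is $\gamma^4$ at the edge of the window. Fluctuations at the scale of the interaction contribute $\gamma^2$ per site, so they cannot be treated as errors, as they are in the usual coarse-graining of Kac models. The phase transition of $\phi^4_2$ itself was proved using reflection positivity [GJS75], which a general Kac interaction lacks.

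We replace reflection positivity by monotonicity, which reduces the problem to a box with free boundary conditions. In such a box the counterterm depends on position, so no choice of the scalar $\beta$ cancels it. To handle this we borrow the main idea of Caraci, Knowles, Ranallo and Torres Giesteira [CKRT26], who met the same obstruction when extending the derivation of $\phi^4_2$ from a Bose gas [FKSS25] to a trap. They give up exact cancellation. They shift the Hubbard–Stratonovich transformation by a function chosen to keep the quadratic form positive, carry the remaining mismatch as an external potential, and redo the Wick ordering. We use this idea, but none of their theorems.

We end the introduction with some neighbouring results. On a torus of macroscopic size, the Glauber dynamics and the Gibbs measure of (1.1) converge to their $\phi^4_2$ counterparts [MW17, HI18]; see [GMW25, CY26, Zha26] for other dimensions and geometries. These limits contain the logarithmic shift of (1.2), but being finite-volume statements they do not locate $\beta_c$. In dimension $d\ge3$, infrared bounds locate $\beta_c$ for reflection positive interactions [FSS76, BCC06]. For finite-range interactions in two dimensions they give no upper bound.

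## 2. Setup and main results

### 2.1. The interaction

Fix $a\in(0,1)$ and let $\gamma>0$ be small.

**Assumption 2.1.** The function $J\colon\mathbb Z^2\to[0,\infty)$ has sum one and is invariant under sign changes and exchange of the coordinates. Moreover,
$$
a\gamma^2\,\mathbf 1_{|x|\le a/\gamma}\le J(x)\le a^{-1}\gamma^2\,\mathbf 1_{|x|\le1/(a\gamma)} .
$$

The constant $D$ from (1.2) is then bounded above and below in terms of $a$. We define
$$
\beta_*:=1+\frac{\gamma^2}{\pi D}\log\frac1\gamma .
$$

**Example 2.2.** If $J$ is uniform on the disc of radius $\gamma^{-1}$, then $D=\frac14+O(\gamma)$ and $\beta_*=1+\frac4\pi\gamma^2\log\gamma^{-1}+o(\gamma^2)$. This $J$ is not of positive type.

### 2.2. The Ising model

For a finite set $\Lambda\subset\mathbb Z^2$ and $h\in\mathbb R$, let
$$
Z_\Lambda(h):=\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Big(\frac\beta2\sum_{x,y\in\Lambda}J(x-y)\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Big).
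$$
We write $\mathbb P_{\Lambda,h}$ and $\mathbb E_{\Lambda,h}$ for the associated probability and expectation. The pressure $p(h):=\lim_{\Lambda\uparrow\mathbb Z^2}|\Lambda|^{-1}\log Z_\Lambda(h)$ is even and convex. For $h\ge0$, its right derivative $m(h)$ is the magnetisation of the plus state. We set
$$
m_*(\beta):=m(0),\qquad\beta_c:=\inf\{\beta:m_*(\beta)>0\}.
$$

### 2.3. Results

Our first theorem locates the critical point.

**Theorem 2.3.** There are $C,\gamma_0>0$, depending only on $a$, such that under Assumption 2.1 and for $\gamma\le\gamma_0$,
$$
|\beta_c-\beta_*|\le C\gamma^2 .
$$

The second describes the ordered phase down to the edge of the critical window.

**Theorem 2.4.** For every $\delta>0$ there is $M=M(a,\delta)$ such that under Assumption 2.1 and for $M\gamma^2\le\lambda\le1/M$,
$$
\Big|\frac{m_*(\beta_*+\lambda)}{\sqrt{3\lambda}}-1\Big|\le\delta .
$$

By Theorem 2.3, the same statement holds with $\beta_c$ in place of $\beta_*$.

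**Remark 2.5.** The error in Theorem 2.3 is optimal for this class of interactions. Indeed, replacing $J$ by $(J+\gamma^2\delta_0)/(1+\gamma^2)$ multiplies $\beta_c$ by $1+\gamma^2$ and changes $\beta_*$ by $o(\gamma^2)$. The same kind of rescaling shows that both theorems hold under the convention in which $J(0)$ is deleted and $J$ is normalised again.

**Remark 2.6.** For a fixed profile $j$, one expects $\gamma^{-2}(\beta_c-\beta_*)$ to converge, with a limit determined by $j$ and the critical mass of $\phi^4_2$. We prove only that it is bounded.

## 3. Strategy of the proof

The constants $C,c>0$ depend only on $a$ and on parameters that have been fixed. We write $\langle f,g\rangle=\sum_xf_xg_x$ and $\|\cdot\|_r$ for the $\ell^r$ norm. Functions on $\Lambda$ are extended by zero. We also use $J$ for the convolution operator, $J^n$ for its powers, and $J_\Lambda$ for its restriction to $\Lambda$. The centred Gaussian measure with covariance $G$ is $\mu_G$.

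To prove Theorem 2.4, it suffices to consider a sequence of parameters $(\gamma,J,\lambda)$ with
$$
\lambda\to0,\qquad\nu:=\gamma^2/\lambda\to0,\qquad D\to D_0>0,
$$
and to show that $m_*(\beta)/m_0\to1$. Here and below
$$
\beta:=\beta_*+\lambda,\qquad m_0:=\sqrt{3\lambda},\qquad\ell:=\frac1{\gamma\sqrt\lambda}.
$$
We fix such a sequence. The notation $o(\cdot)$ refers to it, and all statements are meant to hold far enough along it. The length $\ell$ is the correlation length, and $\lambda^2\ell^2=1/\nu$.

We use two consequences of classical correlation inequalities. The Griffiths inequalities (see [FV17]) give, for $h\ge0$ and $f\colon\Lambda\to[0,\infty)$,
$$
\mathbb E_{\Lambda,h}\,e^{\pm\langle f,\sigma\rangle}\le\exp\big(\|f\|_1\,m(h+\|f\|_\infty)\big). \tag{3.1}
$$
Indeed, the first inequality reduces to the plus sign, and the second bounds the derivative of $t\mapsto\log\mathbb E_{\Lambda,h}e^{t\langle f,\sigma\rangle}$. Next, by [Tho71], $m(h)$ is at most the largest solution of $m=\tanh(\beta m+h)$. Hence
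$$
m(h)\le C\big(\sqrt{\beta-1}+h^{1/3}\big). \tag{3.2}
$$

The analytic work is contained in two propositions.

**Proposition 3.1.** For every $\delta>0$ there is $t\in(0,1)$ such that $m(t\lambda^{3/2})\le(1+\delta)m_0$.

**Proposition 3.2.** For every $\epsilon>0$ there is $K\ge1$ with the following property. Let $B,B'$ be adjacent squares of side $L:=\lceil K\ell\rceil$, and put
$$
M:=\frac1{m_0L^2}\sum_{x\in B}\sigma_x,\qquad M':=\frac1{m_0L^2}\sum_{x\in B'}\sigma_x .
$$
Then $\mathbb E_{B\cup B',0}\big[(M^2-1)^2+(M-M')^2\big]\le\epsilon$.

In the random-cluster representation, Proposition 3.2 produces a cluster of density almost $m_0$ in two adjacent squares. Proposition 3.1 shows that a square has no room for two such clusters. These clusters must therefore merge, which gives long-range order. Only free boundary conditions enter this argument.

Both propositions follow from a Laplace principle with small parameter $\nu$. Since $J$ need not be of positive type, we apply the Hubbard–Stratonovich transformation to a piece of $J$ only. The remainder is an Ising model at high temperature, whose free energy we expand to fourth order. This gives a field $\phi$ whose action is approximately
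$$
\frac12\langle\phi,(1-\beta J_\Lambda)\phi\rangle+\frac1{12}\sum_x\phi_x^4 .
$$
The quadratic part is not positive. We add a mass term to make it positive, and Wick order with respect to the resulting covariance $G$. This generates the counterterm function $G(x,x)$.

In the bulk, $G(x,x)=\beta_*-1+o(\lambda)$, which explains (1.2). At the boundary, $G(x,x)$ can be much smaller, and the mismatch need not be $O(\lambda)$. We keep the mismatch as an external potential, and show that it is $o(\lambda)$ in mean square. Shifting the field by a function then leaves the Ginzburg–Landau functional, up to errors that are $o(\lambda^2)$ per site.

*Outline of the paper.* Section 4 deduces the theorems from the two propositions. Section 5 derives the functional integral and the Laplace principle, and Section 6 applies them to prove the propositions. Section 7, which is independent of Sections 4 and 6, contains the estimates on the Green function.

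## 4. Proof of Theorems 2.3 and 2.4

For a finite set $W$, let $\mathbb Q_W$ be the free random-cluster measure with $q=2$ on the pairs $\{x,y\}\subset W$, with parameters $1-e^{-2\beta J(x-y)}$. We use three standard facts [Gri06].

- Giving the clusters independent uniform signs produces $\mathbb P_{W,0}$.
- For $\Lambda\subset W$, conditionally on all edges not contained in $\Lambda$, the edges in $\Lambda$ stochastically dominate $\mathbb Q_\Lambda$.
- The probability that a given site is connected to distance $n$ is at most $m_*(\beta)+o_{n\to\infty}(1)$, uniformly in $W$.

The coarse-graining below is in the spirit of [Pis96]. Fix $\delta,\eta\in(0,1/6)$.

**Lemma 4.1.** There is $K$ such that, in the setting of Proposition 3.2 and with $\mathbb Q_{B\cup B'}$-probability at least $1-\eta$, some cluster has at least $(1-\delta)m_0L^2$ sites in each of $B$ and $B'$.

*Proof.* For a cluster $\mathcal C$, put $a_{\mathcal C}=|\mathcal C\cap B|/(m_0L^2)$ and $a'_{\mathcal C}=|\mathcal C\cap B'|/(m_0L^2)$. Let $s=\sum a_{\mathcal C}^2$. Given the clusters, the expectation of $(M^2-1)^2+(M-M')^2$ equals
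$$
(s-1)^2+2\Big(s^2-\sum a_{\mathcal C}^4\Big)+\sum(a_{\mathcal C}-a'_{\mathcal C})^2 .
$$
By Proposition 3.2 with $\epsilon=\eta\delta^2/9$, this is at most $\delta^2/9$ with probability at least $1-\eta$. In that case $s\ge1-\delta/3$. Since $s^2-\sum a_{\mathcal C}^4\ge s(s-\max a_{\mathcal C}^2)$, some cluster has $a_{\mathcal C}^2\ge1-2\delta/3$. It satisfies $a_{\mathcal C}\ge1-2\delta/3$ and $a'_{\mathcal C}\ge1-\delta$. ∎

With this $K$, tile $\mathbb Z^2$ by squares $B_i$, $i\in\mathbb Z^2$, of side $L$. Let $W$ be the union of those with $|i|_\infty\le n$. Call $i$ *crowded* if two distinct clusters of the configuration in $W$ each have at least $\frac23m_0L^2$ sites in $B_i$.

**Lemma 4.2.** Any $k$ given indices are all crowded with $\mathbb Q_W$-probability at most $\eta^k$.

*Proof.* By Proposition 3.1, there is a fixed $t$ such that $h=t\lambda^{3/2}$ satisfies $m(h)\le\frac76m_0$. Let $F$ be the union of the $k$ squares. By (3.1),
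$$
\int d\mathbb Q_W\prod_{\mathcal C}\cosh(h|\mathcal C\cap F|)=\mathbb E_{W,0}\,e^{h\sum_{x\in F}\sigma_x}\le e^{\frac76hm_0L^2k}.
$$
If all $k$ indices are crowded, then at most $2k$ clusters together contain at least $\frac43m_0L^2k$ sites of $F$. The product is then at least $4^{-k}e^{\frac43hm_0L^2k}$. The probability is therefore at most $(4e^{-hm_0L^2/6})^k$, and $hm_0L^2\ge t/\nu\to\infty$. ∎

*Proof of Theorem 2.4.* Proposition 3.1 gives $m_*(\beta)\le(1+\delta)m_0$.

For the lower bound, consider the nearest-neighbour bonds $\{i,j\}$ of the coarse lattice. Call a bond *good* if the edges contained in $B_i\cup B_j$ realise the event of Lemma 4.1. This event is increasing. Hence $k$ pairwise disjoint bonds all fail to be good with probability at most $\eta^k$. Call a bond *open* if it is good and neither endpoint is crowded.

Suppose that $k$ given bonds are all closed. Then either at least $k/14$ pairwise disjoint ones among them are not good, or at least $k/8$ of their endpoints are crowded. This has probability at most
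$$
2^k\eta^{k/14}+4^k\eta^{k/8}\le2(4\eta^{1/14})^k .
$$
There are at most $k3^k$ dual circuits of length $k$ around the origin. So if $\eta$ is small in terms of $\delta$, an open path joins $0$ to $\{|i|_\infty=n\}$ with probability at least $1-\delta$, uniformly in $n$.

Two consecutive bonds of such a path share an endpoint that is not crowded. Their large clusters therefore lie in the same cluster of the configuration in $W$. Thus at least $(1-\delta)m_0L^2$ sites of $B_0$ are connected to distance $(n-1)L$. Taking expectations and letting $n\to\infty$ gives $m_*(\beta)\ge(1-\delta)^2m_0$. ∎

*Proof of Theorem 2.3.* Apply Theorem 2.4 with $\delta=1/2$ and $\lambda=M\gamma^2$. This gives $0<m_*(\beta)^2\le7\lambda$, so that $\beta_c\le\beta=\beta_*+M\gamma^2$.

For the other bound we use [DT16, Theorem 2.1], a quantitative form of the sharpness theorem of [ABF87]. It states that every translation invariant ferromagnetic Ising model with summable couplings satisfies $m_*(\beta)^2\ge1-\beta_c^2/\beta^2$ for $\beta>\beta_c$. Hence $\beta_c\ge\beta\sqrt{1-7\lambda}\ge\beta_*-C\gamma^2$. ∎

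## 5. Functional integral representation

In this section $\Lambda$ is a rectangle with sides between $\ell$ and $\gamma^{-6}$, and $0\le h\le\lambda^{3/2}$. We put
$$
S:=\lambda^2|\Lambda|\ge1/\nu,\qquad\kappa:=\beta-1+\lambda,\qquad\rho:=\lambda^{1/5}.
$$
Note that $\gamma^2\le\kappa\le C\lambda\log\lambda^{-1}$. In particular, $\kappa=o(\rho^2)$ and $\rho\kappa^2|\Lambda|=o(S)$.

### 5.1. The Hubbard–Stratonovich transformation

Let $P$ be the convolution square of the uniform distribution on $\{|x|_\infty\le a/(4\gamma)\}$. By Assumption 2.1, there is $\theta=\theta(a)\in(0,1/4)$ with $2\theta P\le J$. Define
$$
A:=2\theta\beta P_\Lambda,\qquad R:=\beta J_\Lambda-A .
$$
Both matrices have entries in $[0,C\gamma^2]$. The matrix $A$ is positive definite with row sums at most $1$, and $R$ has row sums at most $1-\theta$. We transform only $A$; a splitting of this kind was used for a different purpose in [BB19]. This gives
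$$
Z_\Lambda(h)=\int\mu_A(d\xi)\,e^{\Phi(\xi+h)},\qquad\Phi(\xi):=\log\sum_\sigma e^{\frac12\langle\sigma,R\sigma\rangle+\langle\xi,\sigma\rangle}.
$$
Let $\mathbf P$ be the corresponding joint law of $(\sigma,\xi)$. Its $\sigma$-marginal is $\mathbb P_{\Lambda,h}$. Given $\sigma$, the field $\xi$ is Gaussian with mean $A\sigma$ and covariance $A$.

Next, define
$$
T:=1+\kappa-R,\qquad Q:=T-A=\lambda+\beta(1-J_\Lambda),\qquad G:=Q^{-1}-T^{-1},\qquad\phi:=T^{-1}\xi . \tag{5.1}
$$
On every $\ell^r$ we have $\|T\|\le3$ and $\|T^{-1}\|\le1/\theta$. As quadratic forms, $0<G\le Q^{-1}\le1/\lambda$. Since $G^{-1}=T(A^{-1}-T^{-1})T$, the law of $\phi$ under the normalised measure $e^{\frac12\langle\xi,T^{-1}\xi\rangle}\mu_A(d\xi)$ is $\mu_G$.

**Lemma 5.1.** The event $\Omega:=\{\|\xi\|_\infty\le\rho\}$ satisfies $\mathbf P(\Omega)\to1$.

*Proof.* Apply (3.1) to $f_y=s\gamma^{-2}A_{xy}$ with $s=c\rho^3$. Here $\|f\|_1\le s\gamma^{-2}$ and $\|f\|_\infty\le Cs$. For small $c$, (3.2) gives $m(h+Cs)\le\rho/4$. Hence
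$$
\mathbf P\big(|(A\sigma)_x|>\rho/2\big)\le2e^{-s\gamma^{-2}\rho/4}.
$$
The Gaussian variable $\xi_x-(A\sigma)_x$ has variance at most $C\gamma^2$. Since $\rho^4\gamma^{-2}\ge\gamma^{-2/5}$ and $|\Lambda|\le\gamma^{-12}$, a union bound finishes the proof. ∎

### 5.2. The high-temperature part

Write $\mathsf m:=\nabla\Phi$.

**Lemma 5.2.** There are numbers $v_x$, independent of $h$, with $|v_x|\le C\gamma^2$, such that uniformly on $\Omega$,
$$
\Phi(\xi+h)=\Phi(0)+\frac12\langle\phi,T\phi\rangle-V(\phi)+h\sum_x\phi_x+O(\rho\|\phi\|_4^4)+o(S),
$$
where
$$
V(\phi):=\sum_x\Big(\frac1{12}\phi_x^4-\frac12(\kappa-v_x)\phi_x^2\Big).
$$
Moreover, on $\Omega$ we have $\|\mathsf m(\xi)-\phi\|_\infty\le C\rho^3$, and $\sum_{x,y\in B}\partial_y\mathsf m_x(\xi)\le C|B|$ for all $B\subset\Lambda$.

*Proof. Step 1: analyticity.* Fix $x$, let $r=(R_{xy})_{y\ne x}$, and let $\mathsf m^x$ be the magnetisation of the model on $\Lambda\setminus\{x\}$. Put $\chi(s):=\langle r,\mathsf m^x(\xi+sr)\rangle$. Summing over $\sigma_x$ gives
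$$
\mathsf m_x=\tanh w,\qquad w=\xi_x+\frac12\int_{-1}^1\chi(s)\,ds . \tag{5.2}
$$
Choose $\eta\in(0,\pi/4)$ with $\tan((1-\theta/2)\eta)\le\eta$. We claim that for complex $\xi$ with $\|\operatorname{Im}\xi\|_\infty\le\theta\eta/2$, the partition function does not vanish, $|\mathsf m_x|\le1$, and $|\operatorname{Im}\mathsf m_x|\le\eta$.

We use induction on the set of sites, as in the zero-freeness arguments of [BB21]. The induction hypothesis gives
$$
|\operatorname{Im}w|\le\theta\eta/2+(1-\theta)\eta=(1-\theta/2)\eta .
$$
The partition function is a nonzero multiple of $1+e^{2w}$, so it does not vanish. Finally, $|\tanh w|\le1$ and $|\operatorname{Im}\tanh w|\le\tan|\operatorname{Im}w|$ when $|\operatorname{Im}w|\le\pi/4$. This proves the claim.

By Cauchy's estimates, at real $\xi$ and in directions $f,f'$, the first and second derivatives of $\mathsf m_y$ and $\mathsf m^x_y$ are bounded by $C\|f\|_\infty$ and $C\|f\|_\infty\|f'\|_\infty$. This gives the last assertion of the lemma. It also gives $\|\mathsf m\|_\infty\le C\rho$ on $\Omega$, because $\mathsf m(0)=0$.

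*Step 2: the equation for $\mathsf m$.* We derive a form of the TAP equation [TAP77]. Step 1 gives $|\chi'|\le C\gamma^2$ and $|\chi''|\le C\gamma^4$. Hence $w=\xi_x+\chi(0)+O(\gamma^4)$. Conditioning on $\sigma_x$, we also find
$$
\langle r,\mathsf m\rangle=\frac{1+\mathsf m_x}2\chi(1)+\frac{1-\mathsf m_x}2\chi(-1)=\chi(0)+\mathsf m_x\chi'(0)+O(\gamma^4).
$$
Let $v_x$ be the value of $R_{xx}+\chi'(0)$ at $\xi=0$. On $\Omega$, the value at $\xi$ differs from $v_x$ by $O(\rho\gamma^2)$, again by Step 1. Expanding $w=\operatorname{artanh}\mathsf m_x$ gives
$$
T\mathsf m=\xi+(\kappa-v)\mathsf m-\tfrac13\mathsf m^3+e,\qquad|e_x|\le C\big(\rho|\mathsf m_x|^3+\rho\gamma^2|\mathsf m_x|+\gamma^4\big). \tag{5.3}
$$
Applying $T^{-1}$, we obtain for $r=4$ and $r=\infty$
$$
\|\mathsf m-\phi\|_r\le C\rho^2\|\mathsf m\|_r+C\gamma^4|\Lambda|^{1/r}.
$$
In particular, $\|\mathsf m-\phi\|_\infty\le C\rho^3$.

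*Step 3: integration.* Put $\mathsf n:=\|\phi\|_4+\sqrt\kappa\,|\Lambda|^{1/4}$. Step 2 gives $\|\mathsf m(t\xi)-t\phi\|_4\le C\rho^2\mathsf n$ for $t\in[0,1]$. Insert (5.3) into
$$
\Phi(\xi)-\Phi(0)=\int_0^1\langle\phi,T\mathsf m(t\xi)\rangle\,dt,
$$
and replace $\mathsf m(t\xi)$ by $t\phi$ on the right-hand side of (5.3). The main terms integrate to $\frac12\langle\phi,T\phi\rangle-V(\phi)$.

By Hölder's inequality and $\|\kappa-v\|_2\le C\mathsf n^2$, the replacement costs $C\rho^2\mathsf n^4$. The term $e$ contributes at most $C\rho\mathsf n^4$, where we use $\|\phi\|_1\le C\rho|\Lambda|$. Moreover $\rho\mathsf n^4\le C\rho\|\phi\|_4^4+o(S)$. Finally,
$$
\Phi(\xi+h)-\Phi(\xi)=h\sum_x\phi_x+O\big(h(\rho^3+h)|\Lambda|\big),
$$
and this error is $o(S)$. ∎

### 5.3. Wick ordering and the counterterm function

We Wick order with respect to $\mu_G$. With $g_x:=G(x,x)$, we have
$$
V(\phi)=E_0+\sum_x\Big(\frac1{12}{:}\phi_x^4{:}-\frac12b_x\,{:}\phi_x^2{:}\Big),
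$$
where $E_0$ is a constant and
$$
b_x:=\kappa-v_x-g_x=2\lambda+q_x,\qquad q_x:=\beta_*-1-g_x-v_x .
$$
The function $q$ is the mismatch between the scalar shift $\beta_*-1$ and the counterterm function $g+v$.

Proposition 7.2 below provides a function $\bar G$ with $0\le G(x,y)\le\bar G(x-y)$ and $0\le Q^{-1}(x,y)\le\delta_{xy}+\bar G(x-y)$. It also yields
$$
\|\bar G\|_2^2\le C\nu,\qquad\|\bar G\|_4^4\le C\nu^3\lambda^2,\qquad\bar G(0)\le C\gamma^2\log\lambda^{-1},\qquad\|q\|_2^2=o(S). \tag{5.4}
$$
For $u\colon\Lambda\to\mathbb R$, let $N(u):=\langle u,Qu\rangle+\|u\|_4^4$. The next lemma controls the effect of shifting the field by an arbitrary function. Estimates of this type underlie the variational method of [BG20].

**Lemma 5.3.** For every $\delta>0$ there is a continuous function $\mathcal R_\delta\ge0$ with $\int\mathcal R_\delta\,d\mu_G=o(S)$ such that, for all $\zeta,u\colon\Lambda\to\mathbb R$,
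$$
\Big|V(\zeta+u)-E_0-\sum_x\Big(\frac{u_x^4}{12}-\lambda u_x^2\Big)\Big|\le\delta N(u)+\mathcal R_\delta(\zeta).
$$

*Proof.* Write $\mathbf E$ for the expectation over $\zeta\sim\mu_G$. The expression inside the absolute value equals
$$
V_0-\tfrac12\langle q,u^2\rangle+\langle Y,u\rangle+\tfrac12\langle{:}\zeta^2{:},u^2\rangle+\tfrac13\langle\zeta,u^3\rangle,
$$
where $V_0:=V(\zeta)-E_0$ and $Y:=\frac13{:}\zeta^3{:}-b\zeta$. It suffices to treat each term separately.

*The first three terms.* By (5.4), $\|b\|_2^2\le CS$. Wick's theorem gives
$$
\mathbf EV_0^2\le C\big(|\Lambda|\,\|\bar G\|_4^4+\|b\|_2^2\|\bar G\|_2^2\big)\le C\nu S,
$$
so that $\mathbf E|V_0|=o(S)$. Next, $|\langle q,u^2\rangle|\le\delta\|u\|_4^4+\delta^{-1}\|q\|_2^2$. Finally, $|\langle Y,u\rangle|\le\delta\langle u,Qu\rangle+\delta^{-1}\langle Y,Q^{-1}Y\rangle$, and
$$
\mathbf E\langle Y,Q^{-1}Y\rangle\le C|\Lambda|\big(\bar G(0)^3+\|\bar G\|_4^4\big)+C\|b\|_2^2\big(\bar G(0)+\|\bar G\|_2^2\big)=o(S).
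$$

*The last two terms.* Let $j\in\{1,2\}$ and $F:={:}\zeta^j{:}$, extended by zero. Let $n_*$ be the power of two in $(1/(2\lambda),1/\lambda]$. We use the identity
$$
1=(1-J)+\sum_{n\in\{1,2,4,\dots,n_*/2\}}J^n(1-J^n)+J^{n_*}. \tag{5.5}
$$
Since $1-t^n\le n(1-t)$ on $[-1,1]$,
$$
\sum_{x,y}J^n(x-y)(u_x-u_y)^2=2\langle u,(1-J^n)u\rangle\le2nN(u).
$$
Also, $|u_x^{4-j}-u_y^{4-j}|\le C|u_x-u_y|^{1/2}(|u_x|+|u_y|)^{7/2-j}$. Put $r:=8/(2j-1)$. Hölder's inequality with exponents $r$, $4$ and $8/(7-2j)$ gives, for any function $H$ on $\mathbb Z^2$,
$$
|\langle H,(1-J^n)u^{4-j}\rangle|\le Cn^{1/4}\|H\|_r\,N(u)^{1-1/r}.
$$
Let $X:=\|F\|_r+\sum_nn^{1/4}\|J^nF\|_r$, with the sum as in (5.5). Then
$$
\begin{aligned}
|\langle F,u^{4-j}\rangle|&\le CX\,N(u)^{1-1/r}+\|J^{n_*}F\|_{4/j}\,N(u)^{1-j/4}\\
&\le\delta N(u)+C_\delta\big(X^r+\|J^{n_*}F\|_{4/j}^{4/j}\big).
\end{aligned}
$$

It remains to estimate the mean of the last bracket. By Wick's theorem, Hölder's inequality, Lemma 7.1 and Proposition 7.2(ii),
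$$
\mathbf E(J^nF)_x^2\le C(J^n\mathbf 1_\Lambda)_x\,\|J^n\|_{4/3}\,\|\bar G^j\|_4\le C(J^n\mathbf 1_\Lambda)_x\,\gamma^{2j}(n\lambda)^{-1/4}.
$$
Gaussian polynomials of degree at most two satisfy $\mathbf E|Z|^s\le C_s(\mathbf EZ^2)^{s/2}$ for $s\ge2$; see [Jan97]. Since $0\le J^n\mathbf 1_\Lambda\le1$ has sum $|\Lambda|$, it follows that
$$
\big(\mathbf E\|J^nF\|_s^s\big)^{1/s}\le C_s\gamma^j(n\lambda)^{-1/8}|\Lambda|^{1/s}.
$$
The bound for $n=1$ also holds for $F$ itself, by the estimate on $\bar G(0)$ in (5.4). Summing over dyadic $n\le1/\lambda$ gives
$$
\mathbf EX^r\le C(\gamma^j\lambda^{-1/4})^r|\Lambda|=C\nu^{jr/2}S,\qquad\mathbf E\|J^{n_*}F\|_{4/j}^{4/j}\le C\gamma^4|\Lambda|=C\nu^2S .
$$
Both are $o(S)$. ∎

### 5.4. The Laplace principle

For $u\colon\Lambda\to\mathbb R$, define
$$
I(u):=\frac12\langle u,Qu\rangle+\sum_x\Big(\frac{u_x^4}{12}-\lambda u_x^2\Big)=\frac\beta2\langle u,(1-J)u\rangle+\sum_x\Big(\frac{u_x^4}{12}-\frac\lambda2u_x^2\Big),
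$$
and $I_h(u):=I(u)-h\sum_xu_x$. Let $B,B'\subset\Lambda$ have at least $\ell^2$ sites each. We write $\bar u\in\mathbb R^2$ for the pair of averages of $u/\sqrt\lambda$ over $B$ and over $B'$.

**Proposition 5.4.** There is a number $E$, independent of $h$, for which the following hold.

(i) Fix a closed set $\mathcal E\subset\mathbb R^2$, $\epsilon>0$ and $\alpha\in\mathbb R$. If $I_h(u)\ge\alpha S$ whenever $\operatorname{dist}(\bar u,\mathcal E)\le\epsilon$, then
$$
Z_\Lambda(h)\,\mathbf P\big(\Omega\cap\{\bar\phi\in\mathcal E\}\big)\le e^{E-\alpha S+o(S)} .
$$

(ii) If $u_0$ is supported in $\Lambda$, with $\|u_0\|_\infty\le C\lambda^{1/2}$ and $\|(1-J)u_0\|_\infty\le C\lambda^{3/2}$, then
$$
Z_\Lambda(0)\ge e^{E-I(u_0)-o(S)} .
$$

*Proof.* Define
$$
\Theta(\phi):=\Phi(T\phi+h)-\Phi(0)-\tfrac12\langle\phi,T\phi\rangle+E_0,\qquad e^E:=e^{\Phi(0)-E_0}\int\mu_A(d\xi)\,e^{\frac12\langle\xi,T^{-1}\xi\rangle}.
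$$
Then $Z_\Lambda(h)$ times the law of $\phi$ under $\mathbf P$ equals $e^{E+\Theta(\phi)}\mu_G(d\phi)$.

Fix a small $\delta>0$. By Lemma 5.3, (5.4) and $G\le1/\lambda$, the function
$$
\mathcal R_\delta(\zeta)+\rho\|\zeta\|_4^4+\lambda^{3/2}\Big|\sum_x\zeta_x\Big|+S|\bar\zeta|
$$
has mean $o(S)$ under $\mu_G$. Let $\mathcal G$ be the closed set where it is at most four times its mean. Then $\mu_G(\mathcal G)\ge3/4$. By Lemmas 5.2 and 5.3, uniformly over $\zeta\in\mathcal G$ and $u$ with $\|T(\zeta+u)\|_\infty\le\rho$,
$$
\Big|\Theta(\zeta+u)+I_h(u)-\tfrac12\langle u,Qu\rangle\Big|\le2\delta N(u)+o(S). \tag{5.6}
$$

(i) Let $d(\phi)$ be the distance from $\phi$ to $\mathcal G$ in the norm $\langle u,G^{-1}u\rangle^{1/2}$. The Gaussian isoperimetric inequality [Bor75] gives $\mu_G(d>s)\le\frac12e^{-s^2/2}$ for $s\ge0$. As in the generalised Fernique theorem [FO10], this implies
$$
\int e^{(1-\delta)d^2/2}\,d\mu_G\le1/\delta . \tag{5.7}
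$$
Given $\phi$ in the event under consideration, write $\phi=\zeta+u$ with $\zeta\in\mathcal G$ a nearest point. Then $\langle u,Qu\rangle\le d(\phi)^2$. Since $\bar\zeta=o(1)$, we have $\operatorname{dist}(\bar u,\mathcal E)\le\epsilon$, and hence $I_h(u)\ge\alpha S$. Young's inequality gives $N(u)\le CI_h(u)+CS$. Therefore (5.6) implies
$$
\Theta(\phi)-\tfrac{1-\delta}2d(\phi)^2\le-I_h(u)+3\delta N(u)+o(S)\le-\alpha S+C\delta S+o(S).
$$
Integrate using (5.7), and then let $\delta\to0$.

(ii) Put $f:=Qu_0$ and $u:=Gf=u_0-T^{-1}f$. Then $\|u-u_0\|_\infty\le C\lambda^{3/2}$, and
$$
\langle u,Qu\rangle\le\langle u,G^{-1}u\rangle=\langle f,Gf\rangle\le\langle u_0,Qu_0\rangle\le CS .
$$
In particular, $N(u)\le CS$. Shifting the Gaussian measure by $u$ gives
$$
Z_\Lambda(0)=e^{E-\frac12\langle f,Gf\rangle}\int\mu_G(d\zeta)\,e^{-\langle f,\zeta\rangle+\Theta(\zeta+u)} .
$$
Restrict the integral to those $\zeta\in\mathcal G$ with $|\langle f,\zeta\rangle|\le S^{3/4}$ and $\|\zeta\|_\infty\le\rho/6$. This set has measure at least $1/2$. Indeed, $\langle f,\zeta\rangle$ has variance at most $CS$, while $|\Lambda|\le\gamma^{-12}$ and $\rho^2/\bar G(0)\ge\gamma^{-1}$.

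On this set $\|T(\zeta+u)\|_\infty\le\rho$, so (5.6) applies. Replacing $u$ by $u_0$ in $\sum_x(u_x^4/12-\lambda u_x^2)$ costs $O(\lambda^3|\Lambda|)=o(S)$. We obtain $\log Z_\Lambda(0)\ge E-I(u_0)-C\delta S-o(S)$, and let $\delta\to0$. ∎

## 6. Proof of Propositions 3.1 and 3.2

*Proof of Proposition 3.1.* Let $\Lambda$ be a square of side $L=\lfloor\gamma^{-6}\rfloor$. Removing the couplings between translates of $\Lambda$ shows that
$$
\big|\log Z_\Lambda(h)-|\Lambda|\,p(h)\big|\le CL/\gamma=o(S).
$$
Fix $s\in(0,1)$ and put $h=s\lambda^{3/2}$. Dropping the first term of $I$ gives $I_h\ge-\Psi(s)S$, where
$$
\Psi(s):=\max_{y\in\mathbb R}\Big(sy+\frac{y^2}2-\frac{y^4}{12}\Big)=\frac34+\sqrt3\,s+O(s^2).
$$
Proposition 5.4(i) with $\mathcal E=\mathbb R^2$ and Lemma 5.1 give $\log Z_\Lambda(h)\le E+\Psi(s)S+o(S)$.

For a lower bound, take $u_0(x)=m_0\,\psi(x/L)$ with $\psi\in C_c^\infty((0,1)^2)$. Then $\|(1-J)u_0\|_\infty=o(\lambda^{3/2})$, and $I(u_0)/S\to\int(\frac34\psi^4-\frac32\psi^2)$. This limit can be made arbitrarily close to $-\frac34$. Proposition 5.4(ii) gives $\log Z_\Lambda(0)\ge E+\frac34S-o(S)$. Hence
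$$
p(s\lambda^{3/2})-p(0)\le\big(\sqrt3\,s+Cs^2+o(1)\big)\lambda^2 .
$$
Since $p$ is convex and $p\ge p(0)$,
$$
m(s^2\lambda^{3/2})\le\frac{p(s\lambda^{3/2})-p(0)}{(s-s^2)\lambda^{3/2}}\le\frac{1+Cs+o(1)}{1-s}\,m_0 .
$$
It remains to choose $s$ small. ∎

*Proof of Proposition 3.2.* Let $\Lambda=B\cup B'$ and $h=0$. Put $U:=(0,2K)\times(0,K)$ and
$$
\mathcal I(\psi):=\int_U\Big(\frac{D_0}4|\nabla\psi|^2+\frac{\psi^4}{12}-\frac{\psi^2}2\Big),\qquad\psi\in H_0^1(U).
$$
Write $\bar\psi$ for the pair of averages of $\psi$ over the two squares of $U$. Let $\mathcal M:=\{\pm\sqrt3\,(1,1)\}$ and fix $\epsilon>0$.

*Step 1: minimisers.* Minimisers of $\mathcal I$ exist by the direct method. Let $\psi$ be one. Then $|\psi|$ is also a minimiser, so the strong maximum principle shows that $\psi$ does not change sign. Comparison with a function equal to $\sqrt3$ at distance at least one from $\partial U$ gives $\int_U(\psi^2-3)^2\le CK$. Hence $\operatorname{dist}(\bar\psi,\mathcal M)\le C/\sqrt K$. We fix $K$ so large that this is at most $\epsilon$.

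*Step 2: passage to the continuum.* For $\psi\in C_c^\infty(U)$, put $u_0(x)=\sqrt\lambda\,\psi(x/\ell)$. Taylor's formula gives, uniformly in $x$,
$$
(1-J)u_0(x)=-\tfrac D2\lambda^{3/2}\Delta\psi(x/\ell)+o(\lambda^{3/2}).
$$
Thus Proposition 5.4(ii) applies, and $\nu I(u_0)\to\mathcal I(\psi)$. Since $\nu S\to2K^2$, we obtain
$$
\log Z_\Lambda(0)\ge E-\nu^{-1}\big(\min\mathcal I+o(1)\big). \tag{6.1}
$$

Conversely, consider functions $u$ on $\Lambda$ with $\nu I(u)$ bounded above along a subsequence. Define $\psi_\gamma(y):=\lambda^{-1/2}u_{\lfloor\ell y\rfloor}$ and
$$
\tilde\psi_\gamma(k):=\mathbf 1_{|k|_\infty\le\pi\ell}\;\ell^{-2}\lambda^{-1/2}\sum_xu_xe^{-ik\cdot x/\ell}.
$$
Then
$$
\nu I(u)=\frac\beta2\int\frac{1-\hat J(k/\ell)}\lambda\,|\tilde\psi_\gamma(k)|^2\,\frac{dk}{(2\pi)^2}+\int\Big(\frac{\psi_\gamma^4}{12}-\frac{\psi_\gamma^2}2\Big).
$$
Along a further subsequence, $\psi_\gamma$ converges weakly in $L^4$ to some $\psi$ supported in the closure of $U$. Consequently $\bar u\to\bar\psi$, and $\tilde\psi_\gamma\to\hat\psi$ pointwise and boundedly.

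By Lemma 7.1, the multiplier $\lambda^{-1}(1-\hat J(k/\ell))$ converges to $D_0|k|^2/2$ and is at least $c\min(|k|^2,1/\lambda)$. The tails of $|\tilde\psi_\gamma|^2$ are therefore uniformly small, and Parseval's identity gives $\int\psi_\gamma^2\to\int\psi^2$. By Fatou's lemma and weak lower semicontinuity, $\psi\in H_0^1(U)$ and $\mathcal I(\psi)\le\liminf\nu I(u)$.

*Step 3: conclusion.* Let $\mathcal E:=\{y\in\mathbb R^2:\operatorname{dist}(y,\mathcal M)\ge3\epsilon\}$. By Steps 1 and 2, there is $c>0$ such that $\nu I(u)\ge\min\mathcal I+c$ whenever $\operatorname{dist}(\bar u,\mathcal E)\le\epsilon$. Otherwise we would obtain a minimiser with $\operatorname{dist}(\bar\psi,\mathcal M)\ge2\epsilon$. Proposition 5.4(i), (6.1) and Lemma 5.1 now give $\mathbf P(\bar\phi\in\mathcal E)\to0$.

Given $\xi$, the spins have mean $\mathsf m(\xi)$ and covariance $\partial_y\mathsf m_x(\xi)$. We have $\rho^3=o(\sqrt\lambda)$ and $\lambda L^2\to\infty$. Lemma 5.2 therefore shows that $\sqrt3\,(M,M')-\bar\phi\to0$ in probability.

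Finally, take $t$ from Proposition 3.1 with $\delta=1$. The constant $1/(m_0L^2)$ is smaller than $t\lambda^{3/2}$, so (3.1) gives $\mathbb E_{\Lambda,0}\,e^{\pm M}\le e^2$, and likewise for $M'$. This provides uniform integrability. Hence
$$
\limsup\mathbb E_{\Lambda,0}\big[(M^2-1)^2+(M-M')^2\big]\le C\epsilon^2
$$
for $\epsilon\le1$, with an absolute constant $C$. Since $\epsilon$ was arbitrary, the proof is complete. ∎

## 7. Estimates on the Green function

We begin with the random walk generated by $J$. Let $\hat J(k):=\sum_xJ(x)e^{-ik\cdot x}$ for $k\in[-\pi,\pi]^2$.

**Lemma 7.1.** We have
$$
1-|\hat J(k)|\ge c\min\Big(1,\frac{|k|^2}{\gamma^2}\Big),\qquad\hat J(k)=1-\frac{D|k|^2}{2\gamma^2}+O\Big(\frac{|k|^4}{\gamma^4}\Big).
$$
Moreover, $\|J^n\|_r\le(C\gamma^2/n)^{1-1/r}$ for $n\ge1$ and $1\le r\le\infty$.

*Proof.* Since $J\ge2\theta P$ and $\hat P\ge0$, we have $1-|\hat J|\ge2\theta(1-\hat P)$. The function $\hat P$ is the square of a product of two normalised Dirichlet kernels of order comparable to $1/\gamma$. This gives the first bound. The second is Taylor's formula.

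For $n\ge2$, the first bound and $\int\hat J^2\le C\gamma^2$ give
$$
\|J^n\|_\infty\le\int|\hat J|^n\le\int_{|k|\le\gamma}e^{-cn|k|^2/\gamma^2}\,dk+Ce^{-cn}\gamma^2\le\frac{C\gamma^2}n .
$$
The case $n=1$ is part of Assumption 2.1. Interpolation with $\|J^n\|_1=1$ finishes the proof. ∎

Let $\Lambda$, $Q$ and $G$ be as in Section 5.1. Put
$$
z:=\frac\beta{\beta+\lambda},\qquad\bar G:=\sum_{n\ge1}z^nJ^n,\qquad d_x:=\operatorname{dist}(x,\mathbb Z^2\setminus\Lambda).
$$

**Proposition 7.2.**

(i) We have $0\le G(x,y)\le\bar G(x-y)$ and $0\le Q^{-1}(x,y)\le\delta_{xy}+\bar G(x-y)$.

(ii) For $1\le r<\infty$, we have $\|\bar G\|_r^r\le C_r\gamma^{2r}\ell^2$.

(iii) We have $\bar G(0)=\dfrac{\gamma^2}{2\pi D}\log\dfrac1\lambda+O(\gamma^2)$.

(iv) For $x\in\Lambda$,
$$
|G(x,x)-(\beta_*-1)|\le C\gamma^2\Big(\log\frac1\nu+\log_+\frac\ell{d_x}\Big).
$$

The bounds (5.4) follow. Indeed, $\gamma^4\ell^2=\nu$ and $\gamma^8\ell^2=\nu^3\lambda^2$. Since both sides of $\Lambda$ are at least $\ell$, we have $\sum_x\log_+^2(\ell/d_x)\le C|\Lambda|$. Hence (iv) gives $\|q\|_2^2\le C(\nu\log\nu^{-1})^2S=o(S)$.

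*Proof.* (i) Since $1+\kappa=\beta+\lambda$, the Neumann series gives
$$
Q^{-1}=\frac1{1+\kappa}\sum_{n\ge0}z^nJ_\Lambda^n,\qquad G=\sum_{n\ge1}\frac{(\beta J_\Lambda)^n-R^n}{(1+\kappa)^{n+1}}. \tag{7.1}
$$
The claim follows because $0\le R\le\beta J_\Lambda$ entrywise.

(ii) By Lemma 7.1 and $z\le e^{-c\lambda}$,
$$
\|\bar G\|_r\le\sum_{n\ge1}e^{-c\lambda n}(C\gamma^2/n)^{1-1/r}\le C_r\gamma^{2-2/r}\lambda^{-1/r}=C_r\gamma^2\ell^{2/r}.
$$

(iii) We have
$$
\bar G(0)=zJ(0)+\int\frac{z^2\hat J(k)^2}{1-z\hat J(k)}\,\frac{dk}{(2\pi)^2}.
$$
The first term and the region $|k|>\gamma$ contribute $O(\gamma^2)$. For $|k|\le\gamma$, Lemma 7.1 shows that the integrand equals
$$
\Big(1-z+\frac{D|k|^2}{2\gamma^2}\Big)^{-1}+O(1).
$$
Integrating in polar coordinates and using $c\lambda\le1-z\le\lambda$ gives the claim.

(iv) The terms involving $R$ in (7.1) contribute $O(\gamma^2)$ to the diagonal, because $R^n(x,x)\le C\gamma^2(1-\theta)^{n-1}$. Dropping the factor $(1+\kappa)^{-1}$ costs at most $\kappa\bar G(0)=O(\gamma^2)$.

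The difference $J^n(0)-J_\Lambda^n(x,x)$ is the probability that the walk started at $x$ leaves $\Lambda$ and is back at $x$ at time $n$. It vanishes for $n=1$. For $n\ge2$, by time reversal, it is at most twice the probability that this happens with an exit during the first $\lceil n/2\rceil$ steps. Kolmogorov's maximal inequality and Lemma 7.1 therefore bound it by
$$
C\min\Big(1,\frac n{\gamma^2d_x^2}\Big)\,\frac{\gamma^2}n .
$$
Multiplying by $z^n$ and summing over $n$ yields
$$
|G(x,x)-\bar G(0)|\le C\gamma^2\Big(1+\log_+\frac\ell{d_x}\Big).
$$
Finally, (iii) and the definition of $\beta_*$ give
$$
\beta_*-1-\bar G(0)=\frac{\gamma^2}{2\pi D}\log\frac1\nu+O(\gamma^2).
$$
This proves (iv). ∎
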